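\documentclass[12pt]{amsart}
\usepackage[hmarginratio={1:1}]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Pc{\mathcal{P}}
\newcommand\Ec{\mathcal{E}}
\newcommand\Cont{\mathrm{Cont}}
\newcommand\Alm{\mathrm{Alm}}
\newcommand\Tight{\mathrm{Tight}}
\newcommand\OB{\mathrm{OB}}
\newcommand\CH{\mathrm{CH}}
\newcommand\std{\mathrm{std}}
\newcommand\id{\mathrm{id}}
\newcommand\inter{\operatorname{int}}
\renewcommand\phi{\varphi}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{propn}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\title[The $h$-principle for tight contact structures]{The $h$-principle for tight contact structures on open manifolds}
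\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on the interior of a compact manifold with boundary, of dimension at least five, the space of tight contact structures is weakly homotopy equivalent to the space of almost contact structures. The proof removes overtwisted discs, continuously in families, by shrinking the manifold into itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper determines the weak homotopy type of the space of tight contact structures on any open manifold of finite type and of dimension at least five. Writing $\Tight(V)$ and $\Alm(V)$ for the spaces of tight contact structures and of almost contact structures on $V$, our main result is:

\begin{thm}[see \S\ref{subsec:conclusion}]\label{thm:main}
Let $V$ be the interior of a compact connected manifold with non-empty boundary, of dimension $2n+1\ge5$. Then the inclusion $\Tight(V)\to\Alm(V)$ is a weak homotopy equivalence.
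\end{thm}

Thus every almost contact structure on $V$ is homotopic to a tight contact structure, any two such are homotopic through tight contact structures, and the same holds with any number of parameters. There is a companion statement inside a fixed, possibly overtwisted, contact manifold.

\begin{thm}[see \S\ref{subsec:conclusion}]\label{thm:embeddings}
Let $(M,\xi)$ be a contact manifold of dimension $2n+1\ge5$, and let $X$ be a compact connected manifold of the same dimension with non-empty boundary. Then the space of embeddings $X\to M$ whose image has a tight neighbourhood includes into the space of all smooth embeddings $X\to M$ as a weak homotopy equivalence.
\end{thm}

In particular, every closed connected contact manifold of dimension at least five is tight outside a smooth ball (Corollary~\ref{cor:ball}).

Both theorems fail in dimension three. There the Euler class of a tight structure obeys the inequality of \cite{E1} on every closed surface, so that, for instance, only finitely many of the infinitely many homotopy classes of plane fields on $S^2\times\R$ contain a tight structure.

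Let us place these results in context. Gromov \cite{Gr} proved that on an open manifold the space of \emph{all} contact structures is weakly equivalent to $\Alm(V)$. Borman, Eliashberg and Murphy \cite{BEM} proved an $h$-principle for overtwisted structures on all manifolds. Tight structures, by contrast, are the rigid ones, and they remain so on open manifolds. Fauteux-Chapleau and Helfer \cite{FH} extended contact homology to convex open manifolds, and used it to find infinitely many non-isomorphic tight structures on $\R^{2n+1}$ for $n\ge2$, and on certain punctured hypertight manifolds. This invites the question of what the tight structures on a general open manifold look like as a whole. Theorem~\ref{thm:main} says that all their rigidity lies in the failure of Gray stability: up to homotopy, tightness imposes no constraint.

The closest earlier result we know is that of Hern\'andez-Corbato, Mart\'in-Merch\'an and Presas \cite{HMP}, who show that closed contact submanifolds with trivial normal bundle, even overtwisted ones, have tight small neighbourhoods. It concerns codimension at least two and has no parameters. Mori \cite{Mo} showed that the Thurston--Bennequin inequality fails for certain non-convex hypersurfaces in higher dimensions.

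We emphasize two limits of Theorem~\ref{thm:main}. It does not classify tight structures up to isotopy; for $V=\R^{2n+1}$ it reduces to an elementary rescaling argument, and its content lies in manifolds with topology. Also, we do not treat open manifolds of infinite type.

Now let us describe the proof, which has two independent halves. The first (\S\S\ref{sec:preparations}--\ref{sec:h-principle}) shows that $\Tight(V)$ is weakly equivalent to a union of components of $\Alm(V)$. It uses only that tightness passes to open subsets, and we prove it for every class of contact manifolds with that property (Theorem~\ref{thm:hereditary}). Inside a structure that is overtwisted at infinity, the tightness of a domain is certified by a Legendrian link that avoids the domain and has tight complement. A compact family of tight domains needs only finitely many such links. One further link can be smoothly unlinked from all of these by a contact isotopy, and then a single smooth isotopy moves the entire family off the new link while preserving the old certificates.

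Relating two contact structures by surgery through an overtwisted one goes back to Ding and Geiges \cite{DG}; see \cite{CoE,La} for higher dimensions. Contracting a family by finding one more object disjoint from finitely many given ones is a pattern familiar from \cite{GRW}.

The second half (\S\ref{sec:tight}) shows that every component of $\Alm(V)$ contains a tight structure. We build a Liouville cobordism from any closed contact manifold to a hypertight one, by repeatedly adding genus to the base of an open book. The pieces are spinal open books and their fillings \cite{LVW}, closely related to Avdek's Liouville connected sums \cite{Av}. We then reverse the cobordism by the surgery method of Bowden, Crowley and Stipsicz \cite{BCS}.

\subsection{Recollections}\label{subsec:recollections}
We will use the following known results. A few others are stated where they are needed.

\begin{enumerate}[(R1)]
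\item\label{R:gromov} On an open manifold, the space of contact structures includes into the space of almost contact structures as a weak equivalence \cite{Gr,EM}.
\item\label{R:exist} An almost contact structure that is contact near a closed set $A$ is homotopic rel $A$ to a contact structure \cite[Theorem~1.1]{BEM}.
\item\label{R:unique} If two overtwisted contact structures on a connected manifold are joined by a compactly supported homotopy of almost contact structures, then they are related by a compactly supported diffeomorphism (\cite[Theorem~1.2]{BEM} and Gray stability).
\item\label{R:OB} A Liouville domain $P$ and a symplectomorphism $\phi$ of $P$ equal to the identity near $\partial P$ determine a closed contact manifold $\OB(P,\phi)$. Every closed contact manifold of dimension at least three arises in this way \cite{Gi,HH}.
\item\label{R:twist} Let $\tau$ be the positive Dehn twist of $D^*S^n$. Then $\OB(D^*S^n,\tau)$ is the standard sphere, and Legendrian surgery along the zero section of a page composes the monodromy with $\tau$ \cite{vK}. The negative stabilization $\OB(D^*S^n,\tau^{-1})$ is overtwisted \cite[Theorem~1.1]{CMP}.
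\item\label{R:CH} A closed contact manifold has a contact homology algebra $\CH$, and a Liouville cobordism induces a unital homomorphism from the contact homology of its positive end to that of its negative end \cite[\S1]{Pa}. Overtwisted manifolds have $\CH=0$, by \cite[Theorem~1.1]{CMP} and \cite{BvK}.
\end{enumerate}

\subsection{Preliminaries and notation}
\subsubsection{Contact structures}
Contact and almost contact structures are co-oriented, and contact embeddings preserve co-orientations. \emph{Tight} means not overtwisted in the sense of \cite{BEM}. Two contact structures are \emph{formally homotopic} if they are homotopic as almost contact structures. ``Rel $A$'' means fixed on a neighbourhood of $A$. Spaces of maps and of structures carry the compact-open $C^\infty$ topology.

We use two standard facts about a connected contact manifold. First, every germ of a contactomorphism from one point to another extends to a compactly supported contactomorphism (see \cite[\S2.6]{Ge}). Second, contact vector fields span every tangent space. So submanifolds whose dimensions sum to less than the ambient dimension can be made disjoint by a small contactomorphism, supported near their intersection. We call this \emph{general position}.

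\subsubsection{The manifolds $X$ and $V$}
We fix $n\ge2$ and a compact connected $(2n+1)$-manifold $X$ with $\partial X\ne\emptyset$, and we set
\[
V=X\cup\big(\partial X\times[0,\infty)\big),\qquad X_T=X\cup\big(\partial X\times[0,T]\big).
\]
So $V\cong\inter X$. Since $V$ deformation retracts onto every $X_T$, \emph{two contact structures on $V$ that agree near $X$ are formally homotopic rel $X$}.

We write $\Ec$ for the path component of the inclusion in the space of embeddings $X\to V$. Each $u\in\Ec$ extends to a compactly supported diffeomorphism of $V$. We also fix an isotopy of embeddings $\kappa_t\colon V\to V$ with $\kappa_0=\id$ and $\kappa_1(V)\subset\inter X$.

\section{Preparations for the $h$-principle}\label{sec:preparations}
We need three tools: a way to make a structure overtwisted that is invisible away from a Legendrian link, a uniqueness statement for the result, and a way to unlink Legendrian spheres.

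\subsection{Overtwisting along a link}
\begin{lem}\label{lem:model}
There are an overtwisted contact structure $\eta$ on $\R^{2n+1}$, a Legendrian sphere $\Lambda\subset(\R^{2n+1},\eta)$, a compact neighbourhood $N$ of $\Lambda$, and a closed round ball $B$ containing $N$ and an overtwisted disc in its interior, such that:
\begin{enumerate}[(i)]
\item $\eta=\xi_\std$ outside a compact subset of $\inter B$.
\item There is a contact embedding $\Theta\colon(\R^{2n+1}\setminus N,\eta)\to(\R^{2n+1},\xi_\std)$ equal to the identity outside a compact subset of $\inter B$.
\item For each neighbourhood $U$ of $\Lambda$, there is a contactomorphism $c$ of $\eta$, supported in $\inter B$, with $c(N)\subset U$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(S,\eta)=\OB(D^*S^n,\tau^{-1})$. It is overtwisted by \ref{R:twist}. Reversing the circle direction of the open book shows that $S$ is diffeomorphic to the standard sphere. Let $\Lambda$ be the zero section of a page, and let $N=\{|p|\le1,\ |z|\le1\}\subset J^1S^n$ be a standard neighbourhood of it.

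By \ref{R:twist}, Legendrian surgery on two nearby parallel copies of $\Lambda$ turns $(S,\eta)$ into the standard contact sphere. These surgeries can be performed inside $N$, so we obtain a contact embedding $\Theta\colon S\setminus N\to S^{2n+1}_\std$.

Choose $x\in S\setminus N$ outside some overtwisted disc, and identify $S^{2n+1}_\std\setminus\{\Theta(x)\}$ with $(\R^{2n+1},\xi_\std)$. By the disc theorem, there is a diffeomorphism $S\to S^{2n+1}$ that agrees with $\Theta$ near $x$. Using it to identify $S\setminus\{x\}$ with $\R^{2n+1}$ gives (i) and (ii) for any large $B$. For (iii), cut off the contact flow $(q,p,z)\mapsto(q,e^{-t}p,e^{-t}z)$ just outside $N$.
\end{proof}

Every open subset of a contact manifold contains a copy of $(B,\xi_\std)$, so we may make the following definition.

\begin{defn}
Let $\xi$ be a contact structure on $V$, and let $Z\subset V$ be compact. Choose a locally finite family of disjoint copies $B_i\subset V\setminus Z$ of $(B,\xi_\std)$, with infinitely many in each end of $V$. Replace $\xi$ by $\eta$ on each $B_i$. We call the resulting structure $\zeta$ an \emph{overtwisting of $\xi$ outside $Z$}. The union $L$ of the spheres $\Lambda_i\subset B_i$ is its \emph{core link}.
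\end{defn}

\begin{lem}\label{lem:core}
In this situation, let $Q\subset V\setminus L$ be compact. Then some neighbourhood of $Q$ in $(V,\zeta)$ has a contact embedding into $(V,\xi)$ that is the identity at all points outside the balls $B_i$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:model}(iii), there is a contactomorphism $c$ of $\zeta$, supported in the balls, such that each $c(N_i)$ misses $Q$. Take $\Theta\circ c^{-1}$ on $V\setminus\bigcup_ic(N_i)$, where $\Theta$ is applied in each ball.
\end{proof}

\subsection{Structures overtwisted at infinity}
A contact structure on $V$ is \emph{overtwisted at infinity} if, for every $T$, each component of $V\setminus X_T$ is overtwisted. Overtwistings have this property. The next lemma is due to Eliashberg \cite{E2} in dimension three. We deduce it from \cite{BEM}.

\begin{lem}\label{lem:infinity}
Let $\zeta$ and $\zeta'$ be contact structures on $V$ that are overtwisted at infinity and formally homotopic rel $A$, where $A$ is $\emptyset$ or $X$. Then there is a diffeomorphism $f$ of $V$, equal to the identity near $A$, with $f^*\zeta'=\zeta$.
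\end{lem}
\begin{proof}
Choose $0=t_0<t_1<\cdots$ tending to infinity such that every component of every slab $\partial X\times(t_j,t_{j+1})$ is overtwisted for both structures. Set
\[
O=\bigcup_{m\ge1}\partial X\times(t_{3m},t_{3m+2}),\qquad H=\bigcup_{m\ge1}\partial X\times\{t_{3m+1}\}.
\]
We first match the structures near $H$, and then on the pieces between.

In each component of $O$, fix an overtwisted disc for $\zeta$ that misses $H$. Let $\chi\colon V\to[0,1]$ have support in $O$, equal $1$ near $H$, and vanish near these discs. Let $\zeta_t$ be the formal homotopy from $\zeta$ to $\zeta'$. The almost contact structure $x\mapsto\zeta_{\chi(x)}(x)$ is contact near the union of $H$, the discs and $V\setminus O$. By \ref{R:exist}, it is homotopic rel this union to a contact structure $\zeta''$.

On each component of $O$, the structures $\zeta$ and $\zeta''$ are overtwisted and are formally homotopic with compact support. By \ref{R:unique}, they are related by a diffeomorphism of $V$ supported in $O$.

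The homotopy $\zeta_{\chi+t(1-\chi)}$ shows that $\zeta''$ is formally homotopic to $\zeta'$ rel $A\cup H$. Each component of $V\setminus(A\cup H)$ is relatively compact. It contains a component of a slab disjoint from $O$, so it is overtwisted for both $\zeta''$ and $\zeta'$. Applying \ref{R:unique} on each such component finishes the proof.
\end{proof}

\subsection{Unlinking Legendrian spheres}
We first show that a Legendrian sphere can be pushed through another Legendrian submanifold exactly once, with either sign. By a \emph{meridian} of an $n$-dimensional submanifold we mean the boundary of a small normal $(n+1)$-disc, with either orientation.

\begin{lem}\label{lem:crossing}
Let $U$ be a connected contact manifold of dimension $2n+1\ge5$. Let $L\subset U$ be a properly embedded Legendrian submanifold, let $\mu$ be a meridian of $L$, and let $\Lambda\subset U\setminus L$ be an oriented Legendrian sphere. Then there is a compactly supported contactomorphism $\psi$ of $U$ with $\psi(\Lambda)\cap L=\emptyset$ and
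\[
[\psi(\Lambda)]=[\Lambda]+[\mu]\in H_n(U\setminus L).
\]
\end{lem}
\begin{proof}
We begin with a model in $J^1\R^n$, with contact form $dz-\sum p_i\,dq_i$. Write $q=(q_1,q')$ and $p=(p_1,p')$. Let
\[
L_*=\{q'=0,\ p_1=1,\ z=q_1\}.
\]
This Legendrian meets the $p_1$-axis only at the point $e$ where $p_1=1$.

Choose $h\colon\R\to[0,2]$, compactly supported in $(0,\infty)$, whose only critical point with $h\ge1$ is a non-degenerate maximum $x_0$ with $h(x_0)=2$. Put $g(x)=xh(x)$. Choose a compactly supported $\chi\colon\R^{n-1}\to[0,1]$ with $\chi(0)=1$, and put
\[
F_\varepsilon(q)=\varepsilon\,g(q_1/\varepsilon)\,\chi(q'/\sqrt\varepsilon).
\]
The graphs $j^1(tF_\varepsilon)$, $t\in[0,1]$, form a compactly supported Legendrian isotopy of the zero section. As $\varepsilon\to0$, its moving part lies in any given neighbourhood of the segment $I=\{|p_1|\le\max|g'|\}$ of the $p_1$-axis.

With $x=q_1/\varepsilon$, the graph $j^1(tF_\varepsilon)$ meets $L_*$ exactly where
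\[
q'=0,\qquad tg'(x)=1,\qquad tg(x)=x.
\]
The first derivative of $g$ vanishes at $0$, so $x\ne0$, and the last two equations say that $h(x)=1/t$ and $h'(x)=0$. The only solution is $(t,x)=(\frac12,x_0)$. It is transverse because $g(x_0)\neq0$ and $g''(x_0)=x_0h''(x_0)\ne0$. So the isotopy crosses $L_*$ once, transversely, at a point that tends to $e$ as $\varepsilon\to0$.

Now choose a Darboux chart of $U$ that meets $\Lambda$ in the zero section. Using the dilations $(q,p,z)\mapsto(sq,sp,s^2z)$, we may assume that the chart contains $I$. Let $y\in L$ be the centre of $\mu$. All Legendrian germs are isomorphic and $U\setminus\Lambda$ is connected. So there is a contactomorphism $\sigma$, compactly supported in $U\setminus\Lambda$, that takes the germ of $L$ at $y$ to the germ of $L_*$ at $e$. By general position, we may also assume that $\sigma(L)\cap I=\{e\}$.

For small $\varepsilon$, the model isotopy then moves $\Lambda$ across $\sigma(L)$ exactly once, transversely, near $e$. Extend it to a compactly supported contact isotopy and conjugate by $\sigma$. This changes $[\Lambda]$ by $\pm[\mu]$.

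Finally, since $n\ge2$, we have the contactomorphism $(q_2,p_2)\mapsto(-q_2,-p_2)$. It fixes $e$, preserves $L_*$, and reverses the co-orientation of $L_*$. Composing the germ of $\sigma$ with it, if necessary, gives the required sign.
\end{proof}

\begin{propn}\label{propn:unlink}
Let $U$ be a contact manifold diffeomorphic to $\R^{2n+1}$, with $n\ge 2$. Let $L\subset U$ be a properly embedded Legendrian submanifold, and let $\Lambda\subset U$ be a Legendrian sphere. Then there are a compactly supported contactomorphism $\psi$ of $U$ and a smooth closed ball $D\subset U\setminus L$ with $\psi(\Lambda)\subset\inter D$.
\end{propn}
\begin{proof}
By general position, we may assume that $\Lambda\cap L=\emptyset$. Since $U$ is contractible and $L$ has codimension $n+1$, the complement $U\setminus L$ is $(n-1)$-connected, and $H_n(U\setminus L)$ is generated by meridians. After finitely many applications of Lemma~\ref{lem:crossing}, we have $[\Lambda]=0$. By the Hurewicz theorem, $\Lambda$ is then null-homotopic in $U\setminus L$.

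By Haefliger's theorem \cite{Ha}, homotopic embeddings of $S^n$ in a simply connected $(2n+1)$-manifold are smoothly isotopic when $n\ge2$. So $\Lambda$ is smoothly isotopic in $U\setminus L$ to a sphere inside a small ball. Isotopy extension provides $D$.
\end{proof}

\section{Proving the $h$-principle}\label{sec:h-principle}
We proceed in two steps. We first deform families of embeddings into a fixed contact structure, and then we let the contact structure vary.

\subsection{Hereditary classes}
\begin{defn}
A class $\Pc$ of $(2n+1)$-dimensional contact manifolds without boundary is \emph{hereditary} if it contains every such manifold that has a contact embedding into a member of $\Pc$. We write $\Pc(V)$ for the space of contact structures $\xi$ with $(V,\xi)\in\Pc$. A compact subset of a contact manifold is a \emph{$\Pc$-set} if it has an open neighbourhood in $\Pc$.
\end{defn}

The tight manifolds form a hereditary class. So do the manifolds that embed in a given contact manifold, such as $\R^{2n+1}_\std$. For the rest of this section, we fix a hereditary class $\Pc$.

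\begin{defn}
A \emph{$\Pc$-link} in $(V,\zeta)$ is a Legendrian submanifold $L$, with spheres as components, such that:
\begin{enumerate}[(i)]
\item There is a locally finite family of disjoint smooth closed balls in $V$, one for each component, containing that component in its interior.
\item Every compact subset of $V\setminus L$ is a $\Pc$-set.
\end{enumerate}
\end{defn}

The image of a $\Pc$-link under a contactomorphism is a $\Pc$-link. By Lemma~\ref{lem:core}, the core link of an overtwisting of a structure in $\Pc(V)$ is a $\Pc$-link.

\begin{lem}\label{lem:links}
Let $\zeta$ be a contact structure on $V$ that is overtwisted at infinity.
\begin{enumerate}[(i)]
\item If $\zeta$ is formally homotopic to a structure in $\Pc(V)$, then $(V,\zeta)$ contains a $\Pc$-link.
\item If $u\in\Ec$ and $u(X)$ is a $\Pc$-set for $\zeta$, then $(V,\zeta)$ contains a $\Pc$-link disjoint from $u(X)$.
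\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\xi_*\in\Pc(V)$ be formally homotopic to $\zeta$, and let $\zeta_*$ be an overtwisting of $\xi_*$ outside $X$. It agrees with $\xi_*$ near $X$, so it is formally homotopic to $\zeta$. By Lemma~\ref{lem:infinity}, $(V,\zeta)$ is contactomorphic to $(V,\zeta_*)$, and we transport the core link.

(ii) Pulling $\zeta$ back by a compactly supported diffeomorphism extending $u$, we may assume that $u$ is the inclusion. Then $(\inter X_\varepsilon,\zeta)\in\Pc$ for small $\varepsilon>0$. Choose a diffeomorphism $j\colon V\to\inter X_\varepsilon$ equal to the identity near $X$, and set $\xi_*=j^*\zeta\in\Pc(V)$.

An overtwisting $\zeta_*$ of $\xi_*$ outside $X$ agrees with $\zeta$ near $X$, so the two are formally homotopic rel $X$. Now Lemma~\ref{lem:infinity} gives a contactomorphism equal to the identity near $X$. The transported core link is therefore disjoint from $X$.
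\end{proof}

\subsection{Embeddings into a fixed contact structure}
For a contact structure $\xi$ on $V$, let $\Ec^\Pc_\xi\subset\Ec$ be the space of those $u$ for which $u(X)$ is a $\Pc$-set for $\xi$. The following is the heart of the paper.

\begin{propn}\label{propn:key}
If $\xi$ is formally homotopic to a structure in $\Pc(V)$, then the inclusion $\Ec^\Pc_\xi\to\Ec$ is a weak homotopy equivalence.
\end{propn}
\begin{proof}
Let $k\ge0$, and let $(u_s)_{s\in D^k}$ be a continuous family in $\Ec$ with $u_s\in\Ec^\Pc_\xi$ for $s\in\partial D^k$. It suffices to deform it, through such families, to one that lies entirely in $\Ec^\Pc_\xi$.

Choose $Z=X_T$ containing every $u_s(X)$ in its interior. Let $\zeta$ be an overtwisting of $\xi$ outside $Z$, with core link $L_0$. It is formally homotopic to $\xi$ and agrees with $\xi$ near $Z$.

\emph{Step 1: finitely many links.} For each $s\in\partial D^k$, Lemma~\ref{lem:links}(ii) gives a $\Pc$-link in $(V,\zeta)$ disjoint from $u_s(X)$. This link is a closed set, so it also misses $u_{s'}(X)$ for $s'$ near $s$. By compactness, there are $\Pc$-links $L_1,\dots,L_m$ and a closed cover $C_1,\dots,C_m$ of $\partial D^k$ with
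\[
u_s(X)\cap L_a=\emptyset\quad\text{for }s\in C_a.
\]
Apply general position to the components of $L_1,\dots,L_m$ in turn, each inside its own ball. Keeping the displayed property, we may then assume that $L_0,L_1,\dots,L_m$ are pairwise disjoint. Their union $L$ is a properly embedded Legendrian submanifold.

\emph{Step 2: one more link.} By Lemma~\ref{lem:links}(i), $(V,\zeta)$ contains a $\Pc$-link $L'$. Let $\Lambda_i$ be its components and $U_i$ the interiors of their balls. The set $J$ of indices with $U_i\cap Z\ne\emptyset$ is finite.

For each $i\in J$, apply Proposition~\ref{propn:unlink} to $\Lambda_i$ and $L\cap U_i$ in $U_i$. This replaces $L'$ by its image under a contactomorphism of $(V,\zeta)$, which is again a $\Pc$-link. Afterwards each $\Lambda_i$ with $i\in J$ lies in a smooth closed ball $D_i\subset U_i\setminus L$.

Remove from $V$ the submanifold $L$ and the spheres $\Lambda_i$ with $i\notin J$. What remains is a connected open set that contains the balls $D_i$ and is not contained in $Z$. By the disc theorem, it has a compactly supported \emph{smooth} isotopy $h_t$ that moves all the $D_i$ out of $Z$. Extend $h_t$ to $V$ by the identity. The spheres $\Lambda_i$ with $i\notin J$ are fixed and already lie outside $Z$. Hence $g_t=h_t^{-1}$ satisfies
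\[
g_0=\id,\qquad g_t|_L=\id,\qquad g_1(Z)\cap L'=\emptyset.
\]

\emph{Step 3: the deformation.} Put $v_{s,t}=g_t\circ u_s$. If $s\in C_a$, then $v_{s,t}(X)$ misses $L_a$ for all $t$. For every $s\in D^k$, the set $v_{s,1}(X)$ misses $L'$. So $v_{s,t}(X)$ is a $\Pc$-set for $\zeta$ whenever $s\in\partial D^k$ or $t=1$.

It remains to pass from $\zeta$ back to $\xi$. The compact set $Q=\bigcup_{t}g_t(Z)$ misses $L_0$. By Lemma~\ref{lem:core}, a neighbourhood of $Q$ in $(V,\zeta)$ has a contact embedding $\Psi$ into $(V,\xi)$ that is the identity on $Z$. Then $w_{s,t}=\Psi\circ v_{s,t}$ is a continuous family of embeddings with $w_{s,0}=u_s$. It lies in $\Ec^\Pc_\xi$ whenever $s\in\partial D^k$ or $t=1$, as required.
\end{proof}

\subsection{Families of contact structures}
\begin{thm}\label{thm:shrink}
Let $(\xi_s)_{s\in K}$ be a continuous family of contact structures on $V$, parametrized by a compact polyhedron. Suppose that each $\xi_s$ is formally homotopic to a structure in $\Pc(V)$. Then there is a continuous family $u_{s,t}\in\Ec$, $(s,t)\in K\times[0,1]$, such that $u_{s,0}$ is the inclusion and $u_{s,1}(X)$ is a $\Pc$-set for $\xi_s$.
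\end{thm}
\begin{proof}
Let $\Pi$ be the space of paths in $\Ec$ that start at the inclusion, and set
\[
G=\{(s,\gamma)\in K\times\Pi\mid\gamma(1)\in\Ec^\Pc_{\xi_s}\}.
\]
We need a section of the projection $G\to K$.

We claim that $G$ is open in $K\times\Pi$. Suppose that $u(X)\subset U$, where $U$ is open and $(U,\xi_{s_0})\in\Pc$. Choose an open $U'\supset u(X)$ with compact closure in $U$. For $s$ near $s_0$, apply Gray's argument to the linear interpolation between nearby contact forms for $\xi_{s_0}$ and $\xi_s$. The resulting vector field is small near $\overline{U'}$, so its flow gives a contact embedding $(U',\xi_s)\to(U,\xi_{s_0})$. Thus $(U',\xi_s)\in\Pc$. Embeddings near $u$ also have image in $U'$, which proves the claim.

Being the projection from an open subset of a product, $G\to K$ is a Serre microfibration: homotopies of maps from discs can be lifted for a short time. Its fibre over $s$ is the homotopy fibre of $\Ec^\Pc_{\xi_s}\to\Ec$, which is weakly contractible by Proposition~\ref{propn:key}. A Serre microfibration with weakly contractible fibres is a Serre fibration \cite[Lemma~2.2]{We}. Hence a section exists.
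\end{proof}

\begin{thm}\label{thm:hereditary}
For every hereditary class $\Pc$, the inclusion $\Pc(V)\to\Alm(V)$ is a weak homotopy equivalence onto a union of path components.
\end{thm}
\begin{proof}
By \ref{R:gromov}, we may replace $\Alm(V)$ by the space of all contact structures. Let $k\ge1$, and let $(\xi_s)_{s\in D^k}$ be a family of contact structures with $\xi_s\in\Pc(V)$ for $s\in\partial D^k$. It suffices to deform it, through such families, into $\Pc(V)$.

Theorem~\ref{thm:shrink} applies to this family and gives embeddings $u_{s,t}$. Follow the homotopy $\kappa_t^*\xi_s$ by the homotopy $(u_{s,t}\circ\kappa_1)^*\xi_s$. Every structure that occurs is the pullback of $\xi_s$ by an embedding $V\to V$. It therefore lies in $\Pc(V)$ when $s\in\partial D^k$. The final structure embeds in every neighbourhood of $u_{s,1}(X)$ in $(V,\xi_s)$, so it lies in $\Pc(V)$ for all $s$.
\end{proof}

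\section{Tight contact structures}\label{sec:tight}
We now specialize to the class of tight manifolds and show that every component of $\Alm(V)$ is reached. For this we work on closed manifolds.

\subsection{Cobordisms to hypertight manifolds}
Let $\Sigma$ be a torus with an open disc removed. Choose a Liouville form $\lambda_\Sigma$ on $\Sigma$ for which a closed disc $D\subset\inter\Sigma$ is a Liouville subdomain, and put $\Sigma_0=\Sigma\setminus\inter D$. Fix two maps:
\begin{itemize}
\item a retraction $\rho\colon\Sigma\to D$ that maps $\Sigma_0$ smoothly onto $\partial D$, maps $\partial\Sigma$ diffeomorphically to $\partial D$, and is constant along Liouville trajectories in $\Sigma_0$ near $\partial\Sigma_0$;
\item a map $\theta_\Sigma\colon\Sigma\to\Sigma$, homotopic to the identity, that sends $D$ to a base point.
\end{itemize}
Note that $\partial\Sigma$ has infinite order in the free group $\pi_1(\Sigma)$.

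\begin{propn}\label{propn:cobordism}
Every closed contact manifold $M$ of dimension $2m-1\ge1$ is the negative end of a compact Liouville cobordism $W$ with the following properties.
\begin{enumerate}[(i)]
\item There are a retraction $r\colon W\to M$ and an isomorphism of symplectic vector bundles $TW\cong r^*(TW|_M)$ that is the identity over $M$.
\item There are a map $\theta\colon W\to\Sigma^{\times m}$ sending $M$ to the base point, and a contact form for the positive end, such that $\theta\circ\gamma$ is non-contractible for every closed Reeb orbit $\gamma$, simple or not.
\end{enumerate}
\end{propn}
\begin{proof}
We use induction on $m$, and we may assume that $M$ is connected. For $m=1$, take $W=\Sigma_0$, $r=\rho$ and $\theta=\theta_\Sigma$. The isomorphism in (i) exists because $T\Sigma$ is trivial.

For $m>1$, write $M=\OB(P,\phi)$ by \ref{R:OB}, and let $\Gamma=\partial P$. Let $E$, $r_E$ and $\theta_E$ be given by the inductive hypothesis for $\Gamma$. After rescaling and adding pieces of symplectizations, we may assume that the Liouville form $\lambda_E$ extends that of $P$. We may also assume that it restricts on the positive end $\Gamma'$ of $E$ to a form $\alpha'$ as in (ii). Set $P'=P\cup_\Gamma E$.

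\emph{The cobordism.} Let $F\to\partial D$ be the mapping torus of $\phi$. Interpolate linearly between the Liouville form of $P$ and its pullback by $\phi$. This gives a one-form on $F$ that is a Liouville form on each fibre and equals the form of $P$ near $\partial F=\Gamma\times\partial D$. Pull back the bundle and the form by $\rho$ to get a bundle $F_0\to\Sigma_0$, and define
\[
W=(E\times\Sigma)\cup_{\Gamma\times\Sigma_0}F_0.
\]
The projection $W\to\Sigma$ has fibre $P'$ over $\Sigma_0$ and fibre $E$ over $\inter D$. The form on $F_0$ and $\lambda_E$ glue to a form $\lambda^v$ on $W$. We put
\[
\lambda=\lambda^v+C\lambda_\Sigma.
\]
As in Thurston's construction, $d\lambda$ is symplectic for large $C$.

The boundary of $W$ has four faces. For large $C$, the Liouville field points inwards along $\Gamma\times D$ and along $F$. It points outwards along $\Gamma'\times\Sigma$ and along the $P'$-bundle $F'\to\partial\Sigma$. Near the corners $\lambda$ is a product form, so we can round them transversely to the Liouville field. The negative end is then $(\Gamma\times D)\cup F$ with the usual contact form of the open book, so it is $M$.

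\emph{Property (i).} Let $r$ be $r_E\times\rho$ on $E\times\Sigma$, and the natural map $F_0\to F$ on $F_0$. These agree on $\Gamma\times\Sigma_0$ and define a retraction onto $M$.

Split $TW$ into the vertical bundle of $W\to\Sigma$ and its symplectic orthogonal complement. The complement is isomorphic to the pullback of $T\Sigma$, and so is trivial. The vertical bundle is pulled back from $M$ by $r$: on $F_0$ by construction, and on $E\times\Sigma$ by (i) for $E$. The two isomorphisms agree on $\Gamma\times\Sigma_0$, because the one for $E$ is the identity over $\Gamma$. This proves (i).

\emph{Property (ii).} The first component of $\theta\colon W\to\Sigma^{\times(m-1)}\times\Sigma$ is $\theta_E$ on $E\times\Sigma$, and is constant on $F_0$. The second is the projection to $\Sigma$ followed by $\theta_\Sigma$. Both are constant on $M$. We use the restriction of $\lambda$ as the contact form on the positive end. Its Reeb flow preserves each of the following three regions.
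\begin{itemize}
\item On $\Gamma'\times\Sigma$, the Reeb field is the Reeb field $R'$ of $\alpha'$. The first component of $\theta$ detects its closed orbits.
\item On $F'$, the Reeb field is transverse to the fibres, since $d\lambda$ is symplectic on them. A closed orbit projects to a non-zero multiple of $\partial\Sigma$, so the second component of $\theta$ detects it.
\item The rounded corner is a one-parameter family of copies of $\Gamma'\times\partial\Sigma$. On each copy the Reeb field is $aR'+b\,\partial_\vartheta$, where $a$ and $b$ are constants and $\partial_\vartheta$ is the Reeb field of $\partial\Sigma$. The second component of $\theta$ detects a closed orbit if $b\ne0$, and the first does if $b=0$.
\end{itemize}
This proves (ii).
\end{proof}

In particular, the positive end of $W$ is \emph{hypertight}: it has a contact form with no contractible closed Reeb orbit. Since this form may be degenerate, we recall the proof of the following standard fact.

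\begin{lem}\label{lem:hypertight}
A closed hypertight contact manifold has $\CH\ne0$.
\end{lem}
\begin{proof}
Let $\alpha$ be a form with no contractible orbit, and suppose that $\CH=0$. Fix a non-degenerate form $\alpha_0>\alpha$. In its chain complex, $1$ is the boundary of an element of action less than some $A$.

For any non-degenerate $\alpha_1<\alpha_0$, the cobordism map from $\alpha_0$ to $\alpha_1$ is unital and does not increase action. So the same statement holds for $\alpha_1$. Hence some orbit of $\alpha_1$ of action less than $A$ has a non-zero constant term in its differential. By \cite[Theorem~1.1(iv)]{Pa}, this orbit bounds a genus zero holomorphic building with no negative ends, and so it is contractible.

Letting $\alpha_1\to\alpha$ and applying the Arzel\`a--Ascoli theorem gives a contractible orbit of $\alpha$, which is a contradiction.
\end{proof}

\subsection{Reversing the cobordism}
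We will use that the stabilization map
\begin{equation}\label{eq:stable}
SO(2n+1)/U(n)\cong SO(2n+2)/U(n+1)\longrightarrow SO/U
\end{equation}
is $(2n+1)$-connected.

\begin{propn}\label{propn:closed}
Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n+1\ge5$. Then $M$ carries a tight contact structure $\xi''$ that induces the same stable complex structure as $\xi$, up to homotopy.
\end{propn}
\begin{proof}
Let $W$ be as in Proposition~\ref{propn:cobordism}, with positive end $(M',\xi')$. Consider the bordism theory of manifolds equipped with a map to $M$ and an identification of the stable tangent bundle with the pullback of the complex bundle $\xi$. We have $TW|_M=\xi\oplus\C$ and $TW|_{M'}=\xi'\oplus\C$. So property (i) makes $W$ a bordism in this theory between $\id_M$ and $r|_{M'}$, inducing on the two ends the stable complex structures of $\xi$ and $\xi'$. Bordism is a symmetric relation, so there is also such a bordism $r'\colon W'\to M$ running \emph{from $M'$ to $M$}.

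We now follow \cite[\S2]{BCS}. By surgery below the middle dimension in the interior of $W'$ (\cite[Proposition~4]{Kr}, \cite[\S2.1]{BCS}), we may assume that $r'$ is $(n+1)$-connected, keeping the bundle data. Since $r'|_M=\id$, the pair $(W',M)$ is then $n$-connected.

Wall's theorem \cite[Theorem~3]{Wa} states that a cobordism that is $j$-connected relative to one end, with $j$ at most its dimension minus $4$, has a handle decomposition on that end with no handles of index at most $j$. It applies with $j=n$, because $n\le(2n+2)-4$. Turning the decomposition over, $W'$ is built from $M'$ using handles of index at most $n+1$.

By \eqref{eq:stable}, the stable complex structure of $W'$ comes from an almost complex structure that extends $\xi'\oplus\C$ along $M'$. By Eliashberg's theorem \cite[Theorem~13.1]{CE}, such a cobordism of dimension $2n+2\ge6$ has a Weinstein structure in the same homotopy class, with negative end $(M',\xi')$. Let $\xi''$ be the contact structure it induces on the positive end $M$. Its stable complex structure is that of $\xi$.

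By \ref{R:CH}, there is a unital homomorphism $\CH(M,\xi'')\to\CH(M',\xi')$. The target is non-zero by Lemma~\ref{lem:hypertight}. So $\CH(M,\xi'')\ne0$, and $\xi''$ is tight.
\end{proof}

\begin{cor}\label{cor:existence}
Every almost contact structure on $V$ is homotopic to a tight contact structure.
\end{cor}
\begin{proof}
The given structure determines an almost complex structure on $X\times[0,1]$. This induces an almost contact structure on the closed connected manifold $M=\partial(X\times[0,1])$, which restricts to the given one on $X\times\{1\}$. Make it a contact structure by \ref{R:exist}, and let $\xi''$ be as in Proposition~\ref{propn:closed}.

Then $\xi''|_X$ is stably homotopic to the given structure. Since $X$ has the homotopy type of a complex of dimension at most $2n$, the two are homotopic, by \eqref{eq:stable}. So $\kappa_1^*\xi''$ is a tight structure on $V$ in the given class.
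\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:hereditary} to the class of tight manifolds. By Corollary~\ref{cor:existence}, every path component of $\Alm(V)$ is in the image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embeddings}]
Let $k\ge0$, and let $(f_s)_{s\in D^k}$ be a family of embeddings $X\to M$ whose images have tight neighbourhoods for $s\in\partial D^k$. By isotopy extension with parameters, $f_s=\Phi_s\circ f_0$ for a continuous family of diffeomorphisms $\Phi_s$ of $M$. Extend $f_0$ over a thin collar to an embedding $\bar f_0\colon V\to M$, and put $\bar f_s=\Phi_s\circ\bar f_0$. Since $\partial D^k$ is compact, we can make the collar so thin that $\xi_s=\bar f_s^*\xi$ is tight for all $s\in\partial D^k$.

By Corollary~\ref{cor:existence}, Theorem~\ref{thm:shrink} applies to the family $(\xi_s)$ and the class of tight manifolds. Let $u_{s,t}$ be the resulting embeddings. The homotopy $\bar f_s\circ u_{s,t}$ starts at $f_s$, and its image has a tight neighbourhood whenever $s\in\partial D^k$ or $t=1$. This proves the theorem.
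\end{proof}

\begin{cor}\label{cor:ball}
Let $(M,\xi)$ be a contact manifold of dimension at least five.
\begin{enumerate}[(i)]
\item If $M$ is closed and connected, then it contains a smoothly embedded closed ball with tight complement.
\item Every closed connected co-orientable hypersurface $H\subset M$ is isotopic, within any given neighbourhood, to a hypersurface that has a tight neighbourhood.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), apply Theorem~\ref{thm:embeddings} to the inclusion of the complement $X$ of an open ball in $M$. By isotopy extension, the complement of the new image is again a ball. For (ii), apply the theorem to $X=H\times[-1,1]$, with the given neighbourhood as the ambient manifold.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:main} turns questions about $\Tight(V)$ into homotopy theory. For example, $S^{2n}\times\R$ is parallelizable, so for $n\ge2$ we have a weak equivalence
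\[
\Tight(S^{2n}\times\R)\simeq\operatorname{Map}\big(S^{2n},\,O(2n+1)/U(n)\big).
\]
For odd $n\ge3$, this space has infinitely many components, because $\pi_{2n}(SO/U)\cong\mathbb{Z}$. The Euler class of a tight structure then takes arbitrarily large values on $S^{2n}$, whereas for $n=1$ it must vanish.
\end{rmk}

\end{document}
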